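\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hp}{\mathbb H}
\newcommand{\w}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp boundary regularity for 2D Euler uniqueness]{The sharp boundary regularity for uniqueness of the 2D Euler equation}
\author{Claude}
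\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D incompressible Euler equation with bounded vorticity on a bounded simply connected domain. We show that weak solutions are unique on every $C^{1,\alpha}$ domain if and only if $\alpha\ge 1/2$. Agrawal and Nahmod had proved uniqueness for $\alpha>1/2$. We reach the endpoint through a criterion that contains theirs. In the other direction we construct a domain that is $C^{1,1/2}$ up to a power of a logarithm and smooth away from one point, together with a continuous nonnegative initial vorticity having a continuum of bounded solutions. There is no external force.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be the interior of a Jordan curve. The velocity $u$ and pressure $P$ of an ideal fluid in $\Omega$ obey the Euler equation
\begin{equation}\label{eq:Euler}
u_t+(u\cdot\nabla)u=-\nabla P,\qquad \nabla\cdot u=0\quad\text{in }\Omega,\qquad u\cdot n=0\quad\text{on }\partial\Omega .
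\end{equation}
In terms of the vorticity $\w=\nabla\times u$ and the Dirichlet Laplacian $\Delta$, this reads
\[
\w_t+u\cdot\nabla\w=0,\qquad u=\nabla^\perp\Delta^{-1}\w .
\]

Yudovich \cite{Yu} proved that on a smooth domain every $\w_0\in L^\infty(\Omega)$ gives rise to exactly one solution with bounded vorticity. A Lagrangian proof, based on the log-Lipschitz continuity of $u$, is due to Marchioro and Pulvirenti \cite{MP}. The bound on the vorticity cannot simply be dropped. Vishik \cite{Vi} obtained non-uniqueness in $L^p(\R^2)$ with a force, and unforced examples appear in recent preprints of Coiculescu \cite{Co}, Choi \cite{Ch}, and Hou, Qin, Song and Zhang \cite{HQSZ}.

Less is known about the role of the boundary. G\'erard-Varet and Lacave \cite{GL} showed that existence needs no smoothness of $\partial\Omega$. Uniqueness holds on $C^{1,1}$ domains with finitely many corners of angle at most $\pi/2$ \cite{BDT,LMW,DT}. It holds on many rougher domains when $\w_0$ is constant near the boundary \cite{La,LZ,HZ1,HZ2}, and at an obtuse corner under conditions on the sign and support of $\w_0$ \cite{AN1}. Whether it holds on general domains for all bounded data is described as open in \cite{HZ1,AN}.

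The closest work to ours is that of Agrawal and Nahmod \cite{AN}. They proved uniqueness for all $\w_0\in L^\infty(\Omega)$ when a Riemann map $\Psi:\D\to\Omega$ has the following three properties:
\begin{equation}\label{eq:AN}
0<c_0\le|\Psi'|\le c_1,\qquad
\sup_{r<1}\|\Psi'(re^{i\cdot})\|_{\dot H^{1/2}}<\infty,\qquad
\sup_{r<1}\big\|H\big(|\Psi'(re^{i\cdot})|^2\big)\big\|_{L^\infty}<\infty ,
\end{equation}
where $H$ is the Hilbert transform on the circle. This covers $C^{1,\alpha}$ domains with $\alpha>1/2$, as well as $C^{1,\alpha}$ domains with $\alpha>0$ that are convex or have an $H^{3/2}$ boundary. To our knowledge, general $C^{1,\alpha}$ domains with $\alpha\le 1/2$ have remained open, and no domain was known on which uniqueness fails for bounded vorticity; see \cite[\S1.1]{BLTZ} for a recent account.

In this paper we settle the question for every $\alpha$. Our sufficient condition for uniqueness is the following.

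\begin{assumption}\label{ass}
The domain $\Omega$ is the interior of a Jordan curve, and there are a Riemann map $\Psi:\D\to\Omega$ and constants $c_0,c_1,c_2>0$ such that:
\begin{enumerate}
\item $c_0\le|\Psi'|\le c_1$ on $\D$.
\item For $\frac12\le r<1$ and every interval $I$ of length at most $2\pi$,
\[
\Big|\int_I\partial_r|\Psi'(re^{i\theta})|^2\,d\theta\Big|\le c_2\Big(1+|I|\ln\frac1{1-r}\Big).
\]
\end{enumerate}
\end{assumption}

\begin{thm}\label{thm:uniq}
If $\Omega$ satisfies Assumption \ref{ass}, then each $\w_0\in L^\infty(\Omega)$ is the initial vorticity of exactly one Yudovich weak solution of \eqref{eq:Euler} on $[0,\infty)$.
\end{thm}

Yudovich weak solutions are defined in \S\ref{sec:weak}.

\begin{prop}\label{prop:ex}
Assumption \ref{ass} holds for every $C^{1,1/2}$ Jordan domain, and for every Jordan domain satisfying \eqref{eq:AN}.
\end{prop}

Our main result is that uniqueness fails just below this regularity.

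\begin{thm}\label{thm:non}
There are a Jordan domain $\Omega$, with Riemann map $\Psi$, and a function $\w_0\in C(\overline\Omega)$ with $0\le\w_0\le1$, such that:
\begin{enumerate}
\item $\Psi$ is bi-Lipschitz on $\overline\D$ and $C^\infty$ on $\overline\D\setminus\{1\}$, and
\[
|\Psi'(z)-\Psi'(z')|\le C|z-z'|^{1/2}\Big(\ln\frac1{|z-z'|}\Big)^{27}\qquad\text{for }0<|z-z'|\le\tfrac12 .
\]
In particular $\Omega$ is a $C^{1,\alpha}$ domain for every $\alpha<1/2$.
\item There is a continuum of Yudovich weak solutions of \eqref{eq:Euler} on $[0,\infty)$ with initial vorticity $\w_0$. Two of them differ on $[0,T]$ for every $T>0$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $0<\alpha\le1$. Yudovich weak solutions are unique on all $C^{1,\alpha}$ Jordan domains, for all bounded initial vorticities, if and only if $\alpha\ge1/2$.
\end{cor}

The boundary in Theorem \ref{thm:non} lies in $H^s$ for every $s<3/2$, and the first and third conditions of \eqref{eq:AN} hold for it because $\Psi'$ is H\"older continuous and does not vanish on $\overline\D$. So the Sobolev exponent $3/2$ in \cite{AN} is also optimal. We have not tried to find the best power of the logarithm. Our results do not decide uniqueness on domains with obtuse corners or on general convex domains.

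\medskip
\noindent\underline{Strategy of the Proof:} Consider a ripple on the boundary with wavelength $\ell$, slope $\kappa$ and total length $r$. A particle passing over it at height $y$ is delayed by a distance of order $\kappa^2re^{-2y/\ell}$. This second order effect is the classical Stokes drift \cite{St}. It shears the fluid at heights $y\approx\ell$ by the amount $\kappa^2r/\ell$. For $\kappa=\ell^\alpha$ the shear is $r\ell^{2\alpha-1}$, which explains the exponent $1/2$.

At $\alpha=1/2$ the contributions of all scales above $\ep$ add up to a shear of size $\ln(1/\ep)$ per unit length. We use the change of variable introduced in \cite{AN}, which absorbs the factor $|\Psi'|^2$ into the angular variable. It need not be bi-Lipschitz here, so we restart it after each time step of length comparable to $1/\ln(1/\ep)$. Each step costs a constant factor, and the total loss $\ep^{-Ct}$ is acceptable.

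For non-uniqueness we use a sequence of short ripples that accumulate at a point, and a sequence of layers of vorticity at heights $\ell_j\to0$. A fixed vortex carries the layers along the boundary. When the $j$th layer crosses the $j$th ripple, a tiny vertical displacement of this layer becomes a large horizontal one. The displaced layer induces a different velocity on layer $j-1$, which is thereby displaced vertically before it reaches its own ripple. A perturbation of layer $n$ thus reaches a fixed scale, with a size independent of $n$. The general scheme of perturbing the last scale of a finite cascade and passing to a limit is also used by Choi \cite{Ch} for unbounded vorticity, with a different source of amplification.

Each layer must leave its ripple arranged in a precise pattern, although the flow is very unstable. We therefore define the initial vorticity in terms of the later positions of the particles, and solve the resulting equation by Schauder's theorem. No approximate solution is needed.

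In \S\ref{sec:not} we fix notation, and in \S\ref{sec:weak} we collect facts about weak solutions. The local change of variable is studied in \S\ref{sec:change}. In \S\ref{sec:constr} we build the domain and the initial data and analyze the cascade. The main results are proved in \S\ref{sec:main}, and \S\ref{sec:app} contains two elementary estimates.

\section{Notation and Preliminaries}\label{sec:not}

We identify $\R^2$ with $\mathbb C$ and write $z=x+iy$. The unit disc is $\D$, the upper half plane is $\Hp$, and $B(z,r)$ is an open disc. The notation $a\lesssim b$ or $a=O(b)$ means $|a|\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Constants may depend on $\Omega$ and on a bound for the vorticity, except in \S\ref{sec:constr}, where they are absolute. Put $\phi(s)=s\ln(e+1/s)$ and $\phi(0)=0$. This function is increasing, so
\begin{equation}\label{eq:phi}
\phi(s)\le\phi(s+\ep)\le2\ln(1/\ep)\,(s+\ep)\qquad\text{for }s\ge0,\ 0<\ep\le e^{-1}.
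\end{equation}

Every domain in this paper satisfies part (1) of Assumption \ref{ass}. We use two conformal parametrizations $\Phi:U\to\Omega$. The first is $U=\D$, $\Phi=\Psi$. The second is $U=\Hp$, $\Phi=\Psi\circ M$, where $M(z)=(1+iz)/(1-iz)$. In both cases let
\[
\rho=|\Phi'|^2,\qquad d\mu=\rho\,dx\,dy .
\]
Then $\mu$ is a finite measure with bounded density. We regard vorticities as functions on $U$. Let $\zeta^*=1/\bar\zeta$ if $U=\D$ and $\zeta^*=\bar\zeta$ if $U=\Hp$, and set
\begin{equation}\label{eq:b}
K(z,\zeta)=\frac i{2\pi}\Big(\frac1{\bar z-\bar\zeta}-\frac1{\bar z-\overline{\zeta^*}}\Big),\qquad
b(z,t)=\int_UK(z,\zeta)\,\w(\zeta,t)\,d\mu(\zeta).
\end{equation}
By conformal invariance of the Green function, the Biot--Savart law becomes $u\circ\Phi=b/\overline{\Phi'}$. Hence the particle trajectories, viewed in $U$, solve
\begin{equation}\label{eq:flow}
\partial_tZ(\zeta,t)=\frac{b(Z(\zeta,t),t)}{\rho(Z(\zeta,t))},\qquad Z(\zeta,0)=\zeta .
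\end{equation}
For $U=\Hp$ and $\zeta=\xi+i\eta$, direct computation gives
\begin{equation}\label{eq:KH}
|K(z,\zeta)|\le\frac{\eta}{\pi|z-\zeta|^2},\qquad
\Im K(z,\zeta)=\frac{2(x-\xi)y\eta}{\pi|z-\zeta|^2|z-\bar\zeta|^2},\qquad
K(0,\zeta)=\frac\eta{\pi|\zeta|^2}.
\end{equation}

\section{Weak Solutions}\label{sec:weak}

We use the notion of solution of \cite{LZ,AN}.

\begin{definition}
A Yudovich weak solution with initial vorticity $\w_0\in L^\infty(\Omega)$ is a pair $u\in L^\infty([0,\infty);L^2(\Omega))$, $\w=\nabla\times u\in L^\infty(\Omega\times[0,\infty))$ with two properties. First, for a.e.\ $t$ we have $\int_\Omega u(\cdot,t)\cdot\nabla p=0$ for all $p\in H^1(\Omega)$. Second,
\[
\int_0^\infty\!\!\int_\Omega\w\,(\varphi_t+u\cdot\nabla\varphi)=-\int_\Omega\w_0\,\varphi(\cdot,0)\qquad\text{for all }\varphi\in C_c^\infty(\Omega\times[0,\infty)).
\]
\end{definition}

\begin{thm}[\cite{GL}, {\cite[Theorem 3.3 and Lemma 3.4]{AN}}]\label{thm:known}
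Let $\Omega$ be a Jordan domain with $0<c_0\le|\Psi'|\le c_1$, and let $\w_0\in L^\infty(\Omega)$. Then a Yudovich weak solution exists. Every such solution, after a change on a null set, has the following properties. Its velocity is given by the Biot--Savart law. Equation \eqref{eq:flow} has a unique global solution in $U$ for each $\zeta\in U$. The maps $Z(\cdot,t)$ are homeomorphisms of $U$ preserving $\mu$, and $\w(Z(\zeta,t),t)=\w_0(\zeta)$.
\end{thm}

In \cite{AN} these facts are stated under \eqref{eq:AN}, but the proof there, which relies on \cite[Lemma 3.1]{HZ1}, uses only the bounds on $|\Psi'|$. The next estimates are standard; compare \cite{MP}.

\begin{lemma}\label{lem:b}
Let $f$ be bounded, let $Z,\wt Z:U\to U$ preserve $\mu$, and put
\[
b=\int K(\cdot,Z(\zeta))f(\zeta)\,d\mu(\zeta),\qquad \wt b=\int K(\cdot,\wt Z(\zeta))f(\zeta)\,d\mu(\zeta).
\]
\begin{enumerate}
\item On $\overline U$ we have $|b|\lesssim1$ and $|b(z)-b(z')|\lesssim\phi(|z-z'|)$, and $b$ is tangent to $\partial U$.
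\item If $|Z-\wt Z|\le d$ on $\{f\ne0\}$, then $|b-\wt b|\lesssim\phi(d)$ on $U$.
\item $\int|b-\wt b|\,d\mu\lesssim\int\phi(|Z-\wt Z|)\,d\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $K(\cdot,\zeta)$ is tangent to $\partial U$ because the Green function vanishes there. For the other claims in (1) and (2), integrate the kernel bounds of Lemma \ref{lem:kernel} in $\zeta$ and use the invariance of $\mu$. For (3), apply that lemma with $d=|Z(\zeta)-\wt Z(\zeta)|$ and integrate first in $z$.
\end{proof}

\begin{definition}
Let $f:U\times[0,\infty)\to\R$ be bounded and measurable. A \emph{flow with weight $f$} is a family of $\mu$-preserving homeomorphisms $Z(\cdot,t)$ of $U$ that solves \eqref{eq:flow} with
\[
b(z,t)=\int K(z,Z(\zeta,t))\,f(\zeta,t)\,d\mu(\zeta).
\]
\end{definition}

By Theorem \ref{thm:known}, a solution with datum $\w_0$ determines a flow with the time independent weight $\w_0$. Conversely, such a flow gives the solution $\w=\w_0\circ Z^{-1}$, as one sees by differentiating $\int\w_0\,\varphi(\Phi(Z),t)\,d\mu$ in time. So solutions and flows with weight $\w_0$ are in one-to-one correspondence.

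\begin{lemma}\label{lem:compact}
Flows whose weights are bounded by $1$ are equicontinuous on compact subsets of $U\times[0,\infty)$. If $Z^n$ are such flows and their weights converge uniformly to $\w_0(\zeta)$, then a subsequence converges locally uniformly to a flow with weight $\w_0$. If $\w_0$ has compact support in $U$, this flow is unique and the whole sequence converges.
\end{lemma}

\begin{proof}
We may take $U=\D$. By Lemma \ref{lem:b}(1), $|\partial_t(1-|Z|)|\lesssim\phi(1-|Z|)$. Osgood's lemma shows that during a bounded time interval, forward and backward trajectories starting in a compact set stay in a compact set independent of the flow. There $b/\rho$ is bounded and has modulus of continuity $C\phi$. This gives equicontinuity of the flows and of the inverse maps $Z(\cdot,t)^{-1}$.

A subsequence of $Z^n$ therefore converges locally uniformly to a family $Z$ of $\mu$-preserving homeomorphisms. By Lemma \ref{lem:b}(3), for each $t$ the fields $b^n$ converge to $\int K(\cdot,Z)\w_0\,d\mu$ in $L^1(\mu)$. They converge uniformly by Lemma \ref{lem:b}(1), so we can pass to the limit in \eqref{eq:flow}.

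Finally, let $\w_0$ have compact support and let $Z,\wt Z$ be flows with weight $\w_0$. By Lemma \ref{lem:b}(2), $d(t)=\max_{\supp\w_0}|Z-\wt Z|$ satisfies $d(t)\lesssim\int_0^t\phi(d)$ on bounded time intervals. Hence $d=0$, so $b=\wt b$ and $Z=\wt Z$.
\end{proof}

\section{Local change of variable}\label{sec:change}

In this section $\Omega$ satisfies Assumption \ref{ass} and flows are viewed in $\D$. For $z\in\Hp$ let
\[
g(z)=\Psi'(e^{iz}),\qquad R=|g|^2 .
\]
Then $R\approx1$ and $\Delta R=4|g'|^2$, and Cauchy's estimate gives $|\nabla R|\lesssim1/y$. Together with Assumption \ref{ass}(2), this yields
\begin{equation}\label{eq:Ry}
\Big|\int_IR_y(x,y)\,dx\Big|\lesssim1+|I|\ln(e+1/y)\qquad\text{for all bounded intervals $I$ and all }y>0 .
\end{equation}
Fix $0<\ep\le e^{-1}$ and $x_0\in\R$, and put $L=\ln(1/\ep)$. On the rectangle $\Sigma=\{|x-x_0|\le1/L,\ 0<y\le1\}$ define
\[
\Xi(x,y)=\int_{x_0}^xR(s,y)\,ds,\qquad F=\Xi+iy .
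\]
No constant in this section depends on $\ep$ or $x_0$.

\begin{lemma}\label{lem:F}
The following hold for $z,z'\in\Sigma$.
\begin{enumerate}
\item If $y\ge\ep$, then $|\Xi_y|\lesssim1$ and $|\nabla\Xi_y|\lesssim1/y$.
\item $|F(z)-F(z')|+\ep\approx|z-z'|+\ep$.
\item Let $A=(\Xi_y+i)/R$. If $q$ has modulus of continuity $C\phi$ on $\overline\Sigma$ and vanishes for $y=0$, then
\[
|(Aq)(z)|\lesssim L(y+\ep),\qquad|(Aq)(z)-(Aq)(z')|\lesssim L(|z-z'|+\ep).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Ry},
\begin{equation}\label{eq:Xiy}
|\Xi_y|\lesssim1+L^{-1}\ln(e+1/y)\quad\text{on }\Sigma .
\end{equation}

(1) The first bound follows from \eqref{eq:Xiy}. Next, $\Xi_{xy}=R_y=O(1/y)$ and
\[
\Xi_{yy}(x,y)=4\int_{x_0}^x|g'(s+iy)|^2\,ds-R_x(x,y)+R_x(x_0,y).
\]
Consider the rectangle $\Sigma^*=\{s+iv:|s-x_0|\le1/L+y,\ |v-y|\le y/2\}$. The flux of $\nabla R$ through its horizontal sides is $O(1)$ by \eqref{eq:Ry}, since $\ep\le y\le1$. The flux through its vertical sides is $O(1)$ because $|\nabla R|\lesssim1/y$. Hence $\iint_{\Sigma^*}|g'|^2\lesssim1$. The sub-mean value inequality on discs of radius $y/2$ now gives $\int_{|s-x_0|\le1/L}|g'(s+iy)|^2ds\lesssim1/y$, and so $|\Xi_{yy}|\lesssim1/y$.

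(2) By \eqref{eq:Xiy}, $\int_0^\ep|\Xi_y|\,dy\lesssim\ep$. With (1) this gives $|\Xi(x,y)-\Xi(x,y')|\lesssim|y-y'|+\ep$. The claim follows because $\Xi_x\approx1$ and $\Im F=y$.

(3) The first bound follows from $|q|\lesssim\phi(y)$ and \eqref{eq:Xiy}, where for $y<\ep$ we use $y\ln^2(e+1/y)\lesssim\ep L^2$. It implies the second bound when $\min\{y,y'\}\le|z-z'|+\ep$. Otherwise $y\approx y'$ and the segment $[z,z']$ lies above height $\ep$. On this segment $|A|\lesssim1$ and $|\nabla A|\lesssim1/y$, so the difference is at most $C\phi(|z-z'|)+C\phi(y)|z-z'|/y$. Now use \eqref{eq:phi}.
\end{proof}

\begin{lemma}\label{lem:step}
Let $Z,\wt Z$ be the flows of two Yudovich weak solutions, with fields $b,\wt b$. There is $c>0$ such that for all $\zeta\in\D$ and $0\le t_0\le t\le t_0+c/L$,
\[
|Z-\wt Z|(\zeta,t)\lesssim|Z-\wt Z|(\zeta,t_0)+\ep+\int_{t_0}^t|b-\wt b|(\wt Z(\zeta,s),s)\,ds .
\]
\end{lemma}

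\begin{proof}
Choose $c$ so that no trajectory moves by more than $1/(100L)$ in time $c/L$. The claim is then clear if $|Z-\wt Z|(\zeta,t_0)\ge1/(100L)$. Otherwise both trajectories stay within $1/(50L)$ of $Z(\zeta,t_0)$. If $|Z(\zeta,t_0)|\le1/2$, they stay in $B(0,3/4)$, where $b/\rho$ has modulus of continuity $C\phi$. The claim then follows from \eqref{eq:phi} and Gr\"onwall's inequality.

In the remaining case let $x_0$ be an argument of $Z(\zeta,t_0)$, and write $Z=e^{iz(t)}$ and $\wt Z=e^{i\wt z(t)}$ with $z(t),\wt z(t)\in\Sigma$. Define real functions $p,q$ by $p+iq=b(e^{iz},t)/(ie^{iz})$, and define $\wt p,\wt q$ from $\wt b$ in the same way. All four have modulus of continuity $C\phi$, and $q,\wt q$ vanish for $y=0$. Since $\dot z=(p+iq)/R$ and $\Xi_x=R$,
\[
\frac d{dt}F(z)=(p+Aq)(z),\qquad\frac d{dt}F(\wt z)=(\wt p+A\wt q)(\wt z).
\]
By Lemma \ref{lem:F}(3) and \eqref{eq:phi}, the values of $p+Aq$ at $z$ and $\wt z$ differ by at most $CL(|z-\wt z|+\ep)$. The term $|A(q-\wt q)|(\wt z)$ is $O(|b-\wt b|(\wt Z))$ if $\Im\wt z\ge\ep$, and it is $O(L\ep)$ otherwise. By Lemma \ref{lem:F}(2), the function $N=|F(z)-F(\wt z)|+\ep$ therefore satisfies $|N'|\lesssim LN+|b-\wt b|(\wt Z)$. Gr\"onwall's inequality and Lemma \ref{lem:F}(2) finish the proof.
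\end{proof}

\section{Construction of the counterexample}\label{sec:constr}

In this section $U=\Hp$, and we write $Z=X+iY$ for flows. The parameters are
\[
\ell_j=(j!)^{-4},\quad x_j=j^{-2},\quad \sigma_j=j^{24},\quad w_j=j^{-26},\quad r_j=j^{-30},\quad L_j=\ln(1/\ell_j).
\]
The $j$th ripple has wavelength $\ell_j$ and length $r_j$. It is centered at $x_j$, is negligible beyond distance $w_j$, and produces the shear $\sigma_j$. We have $\ell_{j-1}=j^4\ell_j$ and $L_j\le4j\ln j$. Hence
\begin{equation}\label{eq:small}
j^{-3/2}L_j=o(1),\qquad\sigma_jw_jL_j=o(1),\qquad\phi(s)\lesssim L_j(s+\ell_j^2).
\end{equation}

All layer and ripple indices will be at least $J-1$, where $J$ is a large integer. Implicit constants are absolute; in particular they do not depend on $J$, on the indices, or on the flow. The symbol $o(1)$ denotes a quantity bounded by an absolute sequence that tends to $0$ as $j\to\infty$. We take $J$ so large that each such quantity below is as small as needed.

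\subsection{The domain}

Let $\beta(z)=\exp(-(1-iz)^{1/2})$, which is holomorphic for $y>-1$. Since $\Re(1-iz)^{1/2}\ge|1-iz|^{1/2}/\sqrt2$ there, we have $|\beta^{(m)}(z)|\le C_me^{-|z|^{1/2}/2}$ on $\overline\Hp$. Define
\[
h_j(z)=\kappa_j\,e^{iz/\ell_j}\,\beta\Big(\frac{z-x_j}{r_j}\Big),\qquad D_j(y)=\int_\R|h_j(x+iy)|^2\,dx ,
\]
where $\kappa_j>0$ is chosen so that $D_j(\ell_j)=\sigma_j\ell_j$. We have
\[
D_j(y)=\kappa_j^2r_je^{-2y/\ell_j}\int_\R|\beta(s+iy/r_j)|^2\,ds ,
\]
and the last integral is a smooth positive function of $y/r_j$. As $\ell_j=o(r_j)$, it follows that
\begin{equation}\label{eq:D}
\kappa_j\approx j^{27}\ell_j^{1/2},\qquad-D_j'(y)\approx\sigma_j\quad\text{for }0\le y\le2\ell_j .
\end{equation}
We also have
\begin{equation}\label{eq:h}
|h_j^{(m)}(z)|\le C_m\,\kappa_j\ell_j^{-m}\exp\Big(-\frac y{\ell_j}-\frac12\Big|\frac{z-x_j}{r_j}\Big|^{1/2}\Big)\quad\text{on }\overline\Hp .
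\end{equation}
Define $\Psi$ on $\D$ by
\[
\Psi(0)=0,\qquad\Psi'(M(z))=\frac12\prod_{j\ge J}(1+h_j(z)).
\]
For large $J$ we have $|2\Psi'-1|\le1/2$. Thus $\Psi$ is bi-Lipschitz, $\Omega=\Psi(\D)$ is a Jordan domain, and the constants in Lemma \ref{lem:b} are absolute when $|f|\le1$. Moreover
\[
\rho(z)=|1-iz|^{-4}\prod_{j\ge J}|1+h_j(z)|^2\approx1\quad\text{for }|z|\le3 .
\]
Introduce disjoint boxes around the ripples, and the region outside them:
\[
\B_j=\{|x-x_j|<w_j,\ 0\le y<\ell_{j-1}/2\},\qquad\G=\{z\in\Hp:|z|\le3\}\setminus\bigcup_{j\ge J}\B_j .
\]
Finally, put
\[
\rho_j=\frac\rho{|1+h_j|^2},\qquad Q_j(x,y)=\int_{-\infty}^x\big(|1+h_j(s+iy)|^2-1\big)\,ds .
\]

\begin{lemma}\label{lem:domain}
\begin{enumerate}
\item $\Psi$ has the regularity stated in Theorem \ref{thm:non}(1).
\item $|\nabla\rho|\lesssim1$ on $\G$, and $|\nabla\rho_j|\lesssim1$ on $\G\cup\B_j$.
\item $|Q_j|+\ell_j|\partial_yQ_j|\lesssim\sigma_j\ell_je^{-y/\ell_j}$ on $\Hp$. Also $Q_j=o(\ell_j)$ for $x\le x_j-w_j$, and $Q_j=D_j(y)+o(\ell_j)$ for $x\ge x_j+w_j$.
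\end{enumerate}
\end{lemma}

\begin{proof}
Outside $\B_j$ we have $y/\ell_j\ge j^4/2$ or $|z-x_j|/r_j\ge j^4$. The exponential in \eqref{eq:h} is then at most $e^{-j^2/2}$, which decays faster than every power of $\ell_j$. This proves (2).

Differentiating $h_j\circ M^{-1}$ produces powers of $1+|z|$, and these are absorbed by the square root of the exponential in \eqref{eq:h}. Since the boxes shrink to $0$, the product defining $\Psi'$ converges in $C^\infty$ away from $M(0)=1$. On all of $\overline\D$, the function $h_j\circ M^{-1}$ is $O(\kappa_j)$ and its derivative is $O(\kappa_j/\ell_j)$. Given $0<d\le1/2$, let $m$ be the first integer with $\ell_m\le d$. Then $m\lesssim\ln(1/d)$, and the modulus of continuity of $\Psi'$ at $d$ is bounded by
\[
C\sum_j\kappa_j\min\{1,d/\ell_j\}\lesssim m^{27}\big(d\,\ell_{m-1}^{-1/2}+\ell_m^{1/2}\big)\lesssim d^{1/2}\ln^{27}(1/d).
\]
This proves (1).

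For (3), note that $\partial_yQ_j=2\Re(ih_j)+\int_{-\infty}^x\partial_y|h_j|^2\,ds$. By \eqref{eq:h},
\[
|\partial_yQ_j|\lesssim(\kappa_j+\kappa_j^2r_j/\ell_j)\,e^{-y/\ell_j}\lesssim\sigma_je^{-y/\ell_j}.
\]
Integrating from $y=\infty$ bounds $Q_j$. Cauchy's theorem gives $\int_\R h_j(s+iy)\,ds=0$, so $Q_j(+\infty,y)=D_j(y)$. The last two claims follow since $\int_{|s-x_j|\ge w_j}|h_j(s+iy)|\,ds=o(\ell_j)$ by \eqref{eq:h}.
\end{proof}

\subsection{Motion of the layers}

Fix a continuous function $\w_*$ with $0\le\w_*\le1$, supported in $B(i,1/2)$ and equal to $1$ on $B(i,1/4)$. We call a flow \emph{admissible} if its weight satisfies $\w_*\le f\le1$.

For an admissible flow, the image of $\supp\w_*$ stays in $B(i,3/4)$ for a fixed time. During this time $b(0,t)\gtrsim1$, because $K(0,\cdot)>0$ by \eqref{eq:KH}. By Lemma \ref{lem:b}(1) there is thus an absolute $c_*>0$ such that
\begin{equation}\label{eq:speed}
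\Re b(z,t)/\rho(z)\approx1\qquad\text{for }|z|\le c_*,\ 0\le t\le c_* .
\end{equation}

For $j\ge J-1$ the $j$th \emph{layer} is the row of discs
\[
\Lambda_j=\bigcup_{k=1}^{j^{17}}\overline{B(z_{j,k},\ell_j/4)},\qquad z_{j,k}=-\sigma_{j+1}\ell_{j+1}+kj^2\ell_j+i\ell_j .
\]
The layers are pairwise disjoint. Since $\sigma_{j+1}\ell_{j+1}=(j+1)^{20}\ell_j$, for $j\ge J$ we have
\begin{equation}\label{eq:init}
\zeta=o(\sigma_j\ell_j)\quad\text{on }\Lambda_j,\qquad\zeta=-\sigma_j\ell_j+o(\sigma_j\ell_j)\quad\text{on }\Lambda_{j-1}.
\end{equation}

Given an admissible flow and $j\ge J$, we use $\gamma_j(t)=X(z_{j-1,1},t)$ as a clock. By \eqref{eq:speed}, $\gamma_j'\approx1$ until $\gamma_j$ reaches $x_{j-1}$. This happens at a time $T_j\approx j^{-2}$, so $T_j\le j^{-3/2}$. Within $[0,T_j]$ define two times and two intervals by
\begin{gather*}
\gamma_j(s_j)=x_j-3w_j,\qquad\gamma_j(s_j')=x_j+3w_j,\\
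\I_j^-=\{\gamma_j\le x_j-2w_j\},\qquad\I_j^+=\{x_j+2w_j\le\gamma_j\le x_{j-1}-2w_{j-1}\}.
\end{gather*}
The next lemma says that layers $j$ and $j-1$ move almost rigidly before and after the $j$th ripple, and that this ripple shears layer $j$.

\begin{lemma}\label{lem:motion}
Let $Z$ be admissible and $j\ge J$. For $\zeta,\zeta'\in\Lambda_{j-1}\cup\Lambda_j$ write $W(t)=Z(\zeta,t)-Z(\zeta',t)$.
\begin{enumerate}
\item If $\zeta$ lies in any layer and $t\le j^{-3/2}$, then $|Y(\zeta,t)-\Im\zeta|\le o(1)(\Im\zeta+\ell_j^2)$.
\item If $t,t'$ both lie in $\I_j^-$ or both lie in $\I_j^+$, then
\[
|W(t')-W(t)|\le o(1)\big(|W(t)|+\ell_j^2\big).
\]
Moreover $B(Z(\zeta,t),\ell_j/8)\subset\G$ for $\zeta\in\Lambda_j$ and $t\in\I_j^-$.
\item Let $\zeta\in\Lambda_j$ and $\zeta'\in\Lambda_{j-1}$. If $t\in\I_j^-$, $t'\in\I_j^+$ and $\gamma_j(t')-\gamma_j(t)\le8w_j$, then
\[
\Re W(t')=\Re W(t)-D_j(Y(\zeta,t))+o(\ell_j).
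\]
\item $\gamma_{j+1}(s_j)=x_j-3w_j+o(w_j)$. In particular $s_j-s_{j+1}'\approx j^{-3}$ and $[s'_{j+1},s_j]\subset\I_{j+1}^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Im b=0$ on $\R$, we have
\begin{equation}\label{eq:Ydot}
|\partial_tY|\lesssim\phi(Y)\lesssim L_j(Y+\ell_j^2).
\end{equation}
Lemma \ref{lem:gron} and \eqref{eq:small} give (1).

\emph{Before the ripple.} The convex set $\{|z|\le3,\ x\le x_j-w_j,\ y\ge\ell_j/2\}$ lies in $\G$. As long as both layers remain in it, Lemmas \ref{lem:b}(1) and \ref{lem:domain}(2) give $|W'|\lesssim L_j(|W|+\ell_j^2)$. Lemma \ref{lem:gron} then gives the estimate in (2), and with \eqref{eq:init} it gives $|W|\lesssim\sigma_j\ell_j=o(w_j)$. Compare each particle with the clock particle and use (1). We find that for $t\in\I_j^-$ both layers stay at distance more than $\ell_j/8$ from the boundary of this convex set. By continuity, (2) holds on all of $\I_j^-$. Taking $\zeta=z_{j,1}$ and $\zeta'=z_{j-1,1}$ we obtain (4), because $x_j-x_{j+1}\approx j^{-3}$.

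\emph{Crossing the ripple.} The time interval on which $|\gamma_j-x_j|\le6w_j$ has length $O(w_j)$ and contains the times $t,t'$ of (3). During this interval both layers lie in a rectangle $\{|x-x_j|\le Cw_j,\ \ell_j/2\le y\le1\}\subset\G\cup\B_j$. Since $1+\partial_xQ_j=\rho/\rho_j$,
\[
\partial_t\big(X+Q_j(Z)\big)=\frac{\Re b(Z,t)}{\rho_j(Z)}+\partial_yQ_j(Z)\,\partial_tY .
\]
The last term is $O(L_j\sigma_j\ell_j)$ by Lemma \ref{lem:domain}(3) and \eqref{eq:Ydot}. The function $\Re b/\rho_j$ has modulus of continuity $C\phi$ on the rectangle. Put
\[
V(t)=\Re W(t)+Q_j(Z(\zeta,t))-Q_j(Z(\zeta',t)).
\]
Then $|W|\le|V|+C\sigma_j\ell_j$, and so $|V'|\lesssim L_j(|V|+\sigma_j\ell_j)$. At the start of the interval $|V|\lesssim\sigma_j\ell_j$. Hence the oscillation of $V$ on the interval is $O(w_jL_j\sigma_j\ell_j)=o(\ell_j)$, and $|W|\lesssim\sigma_j\ell_j$ throughout.

In the situation of (3), both particles therefore lie in $\{x\le x_j-w_j\}$ at time $t$, and in $\{x\ge x_j+w_j\}$ at time $t'$. We have $Q_j(Z(\zeta',t'))=o(\ell_j)$, since $Y(\zeta',t')\ge j^4\ell_j/2$. So Lemma \ref{lem:domain}(3) gives
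\[
\Re W(t')+D_j(Y(\zeta,t'))=\Re W(t)+o(\ell_j).
\]
By \eqref{eq:D} and \eqref{eq:Ydot}, replacing $Y(\zeta,t')$ by $Y(\zeta,t)$ costs $O(\sigma_jw_jL_j\ell_j)=o(\ell_j)$. This proves (3).

\emph{After the ripple.} At the start of $\I_j^+$ we know that $|W|\lesssim\sigma_j\ell_j$. The first argument now applies in the convex set $\{x_j+w_j\le x\le x_{j-1}-w_{j-1},\ 0<y\le1\}\subset\G$. It gives (2) on $\I_j^+$.
\end{proof}

In particular, the discs of a layer stay well separated:
\begin{equation}\label{eq:sep}
|X(z_{j,k},t)-X(z_{j,k'},t)|\ge\tfrac12|k-k'|\,j^2\ell_j\qquad\text{for }j\ge J,\ t\le s_j .
\end{equation}

\subsection{The initial vorticity}

Fix continuous cutoffs $\theta_j$ and $\vartheta$ with values in $[0,1]$, as follows. The function $\theta_j$ is supported in $\Lambda_j$ and equals $1$ on each $B(z_{j,k},\ell_j/8)$. The function $\vartheta$ is supported in $[1,4]$ and equals $1$ on $[2,3]$. For an admissible flow $Z$, for $j>J$ and for $1\le k\le(j-1)^{17}$, let
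\begin{equation}\label{eq:chi}
\chi_{j,k}(\zeta)=\theta_j(\zeta)\,\vartheta\Big(\frac{X(z_{j-1,k},s_j')-X(\zeta,s_j')}{\ell_{j-1}}\Big).
\end{equation}
We call $\{\chi_{j,k}>0\}$ the $k$th \emph{packet} of layer $j$. Its particles leave the $j$th ripple slightly to the left of the $k$th disc of layer $j-1$.

\begin{lemma}\label{lem:area}
The packets are pairwise disjoint, and $\int\chi_{j,k}\,d\mu\gtrsim j^{-3}\ell_j^2$.
\end{lemma}

\begin{proof}
Disjointness follows from \eqref{eq:sep} for layer $j-1$, since $s_j'<s_{j-1}$.

Fix $m\le j^{17}$. By Lemma \ref{lem:motion}(2), the homeomorphism $Z(\cdot,s_j)$ maps $\partial B(z_{j,m},\ell_j/8)$ outside the disc $B(Z(z_{j,m},s_j),\ell_j/10)$. So the image of $B(z_{j,m},\ell_j/8)$ contains this disc. By Lemma \ref{lem:motion}(1) it contains the square
\[
|x-X(z_{j,m},s_j)|\le\ell_j/20,\qquad|y-\ell_j|\le\ell_j/20 .
\]
Suppose that $Z(\zeta,s_j)=x+iy$ lies in this square, and put $a(x)=x-X(z_{j-1,k},s_j)$. By Lemma \ref{lem:motion}(3), the numerator in \eqref{eq:chi} equals $D_j(y)-a(x)+o(\ell_j)$. By \eqref{eq:init} and Lemma \ref{lem:motion}(2),
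\[
a(x)=(1+o(1))\sigma_j\ell_j=D_j(\ell_j)+o(\sigma_j\ell_j).
\]
Fix $x$. By \eqref{eq:D}, the heights $y\in[0,2\ell_j]$ with $\frac94\ell_{j-1}\le D_j(y)-a(x)\le\frac{11}4\ell_{j-1}$ form an interval of length comparable to $\ell_{j-1}/\sigma_j$, lying within $o(\ell_j)$ of $\ell_j$. For these heights $\chi_{j,k}(\zeta)=1$. The $j^{17}$ squares are disjoint and $Z(\cdot,s_j)$ preserves $\mu$, so
\[
\int\chi_{j,k}\,d\mu\gtrsim j^{17}\,\ell_j\,\ell_{j-1}/\sigma_j=j^{-3}\ell_j^2 .\qedhere
\]
\end{proof}

We give every packet of layer $j$ the circulation $j^{-4}\ell_j^2$, by setting
\begin{equation}\label{eq:wj}
\w_j[Z]=j^{-4}\ell_j^2\sum_k\frac{\chi_{j,k}}{\int\chi_{j,k}\,d\mu},\qquad\text{so that}\qquad0\le\w_j[Z]\lesssim\frac1j .
\end{equation}
For fixed $j$, Lemmas \ref{lem:compact} and \ref{lem:area} show that the functions $\w_j[Z]$, with $Z$ admissible, are equicontinuous. If admissible flows converge locally uniformly to an admissible flow, then their times $s_j'$ converge, because $\gamma_j'\approx1$. Hence the functions $\w_j[Z]$ converge uniformly.

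\begin{lemma}\label{lem:fixed}
For every $n>J$ there is an admissible flow $Z^n$ whose weight is the time independent function
\[
\w_0^n=\w_*+\sum_{j=J+1}^n\w_j[Z^n].
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of continuous $f:\Hp\to[0,1]$ that vanish outside $\Lambda_{J+1}\cup\dots\cup\Lambda_n$. It is convex and closed in the uniform norm. For $f\in\mathcal K$, Theorem \ref{thm:known} and Lemma \ref{lem:compact} give a unique flow $Z_f$ with weight $\w_*+f$, and it depends continuously on $f$. By \eqref{eq:wj} and the remarks after it, $f\mapsto\sum_{j=J+1}^n\w_j[Z_f]$ is a continuous map of $\mathcal K$ into a compact subset of $\mathcal K$. Schauder's theorem gives a fixed point.
\end{proof}

\subsection{The cascade}

Fix $n>J$. In this subsection the times $s_j,s_j'$ and the packets are always those of $Z^n$. For $a\in[0,1]$ define a flow $Z^{n,a}$ as follows. It equals $Z^n$ up to time $s_n'$. At that time we multiply the vorticity carried by layer $n$ by $1-a$, and continue with the Euler evolution. Thus $Z^{n,a}$ is admissible, with weight
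\begin{equation}\label{eq:weight}
\w_0^n-a\,\mathbf 1_{\{t\ge s_n'\}}\,\w_n[Z^n].
\end{equation}
The vorticity at time $s_n'$ has compact support. So by Lemma \ref{lem:compact}, $Z^{n,a}$ is well defined and depends continuously on $a$.

Write $Z=Z^n$ and $\wt Z=Z^{n,1}$. For $J\le j<n$ let
\[
S_j=\supp\w_*\cup\Lambda_J\cup\dots\cup\Lambda_j,\qquad d_j(t)=\max_{\zeta\in S_j}|Z(\zeta,t)-\wt Z(\zeta,t)|,\qquad\delta_j=j^{-19}\ell_j .
\]

\begin{prop}\label{prop:cascade}
There are absolute constants $c,C>0$ such that, for $J$ large and $J\le j<n$,
\[
d_j(s_j)\le C\delta_j,\qquad Y(\zeta,s_j)-\wt Y(\zeta,s_j)\ge c\,\delta_j\quad\text{for all }\zeta\in\Lambda_j .
\]
\end{prop}

\begin{proof}
We argue by downward induction on $j$. For $j=n-1$ we assume nothing. For $j<n-1$ we assume only that
\begin{equation}\label{eq:IH}
d_{j+1}(s_{j+1})\le j^{1/2}\delta_{j+1},\qquad|Y-\wt Y|(\cdot,s_{j+1})\ge j^{-1/2}\delta_{j+1}\quad\text{on }\Lambda_{j+1}.
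\end{equation}
From this we derive the conclusion with absolute constants. For large $J$ the conclusion implies the hypothesis \eqref{eq:IH} of the next step, so the constants do not deteriorate.

Put $v_j=j^{-16}\ell_j=j^3\delta_j$. Split $b=b^{\rm up}+b^{\rm mid}+b^{\rm low}$, according to whether the particle generating the field starts in $S_j$, in $\Lambda_{j+1}$, or in a layer of higher index. Split $\wt b$ in the same way.

\smallskip
\noindent\textbf{Step 1: Rough bounds.} Let $t\le s_j$. By \eqref{eq:KH}, vorticity of size $O(1/j)$ confined to a strip $\{0<y<2\ell\}$ with $\ell\le\ell_{j+1}$ generates a field of size $O(\ell^2/(j\ell_j))$ in $\{y\ge\ell_j/2\}$. So \eqref{eq:wj} and Lemma \ref{lem:motion}(1) give
\begin{equation}\label{eq:rough}
|b^{\rm mid}|+|\wt b^{\rm mid}|\lesssim j^{-9}\ell_j,\qquad|b^{\rm low}|+|\wt b^{\rm low}|\lesssim j^{-17}\ell_j=v_j/j\qquad\text{for }y\ge\ell_j/2 .
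\end{equation}
The two weights agree on $S_j$, so $|b^{\rm up}-\wt b^{\rm up}|\lesssim\phi(d_j)$ by Lemma \ref{lem:b}(2).

Let $\zeta\in S_j$. Then $Y(\zeta,t)\ge\ell_j/2$. As long as $d_j<\ell_j/8$, the segment from $Z(\zeta,t)$ to $\wt Z(\zeta,t)$ lies in $\G$. Both facts are clear on $\supp\w_*$, and on $\Lambda_m$ they follow from Lemma \ref{lem:motion} with index $m$, because $s_j\le s_m$ for $m\le j$. Thus the values of $\wt b/\rho$ at the endpoints of the segment differ by $O(\phi(d_j))$. With \eqref{eq:small} we obtain
\begin{equation}\label{eq:diff}
\partial_t(Z-\wt Z)=\frac{(b^{\rm mid}-\wt b^{\rm mid})(Z,t)}{\rho(Z)}+O\big(L_jd_j+v_j/j\big)\qquad\text{on }S_j .
\end{equation}
Since $s_j\lesssim j^{-2}$, Gr\"onwall's inequality and \eqref{eq:rough} give
\begin{equation}\label{eq:dj}
d_j(t)\lesssim j^{-11}\ell_j .
\end{equation}
By continuity, \eqref{eq:diff} and \eqref{eq:dj} hold on all of $[0,s_j]$.

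If $j<n-1$, the same argument on $[s_{j+1},s_{j+1}']$, together with $d_j\le d_{j+1}$ and \eqref{eq:IH}, gives
\begin{equation}\label{eq:start}
d_j(s_{j+1}')\lesssim j^{1/2}\delta_{j+1}+w_j\,j^{-9}\ell_j=o(\delta_j).
\end{equation}
If $j=n-1$, then $d_j(s_{j+1}')=0$.

\smallskip
\noindent\textbf{Step 2: Positions of the packets.} Let $I=[s_{j+1}',s_j]$ and $\xi_k(t)=X(z_{j,k},t)$. By \eqref{eq:dj}, the clocks $\gamma_{j+1}$ of the two flows differ by $o(w_j)$ on $[0,s_j]$. In view of Lemma \ref{lem:motion}(4), we have $s_{j+1}\in\I_{j+1}^-$ and $I\subset\I_{j+1}^+$ for both flows. Lemma \ref{lem:motion}(3) also applies to both, with the times $s_{j+1}$ and $s_{j+1}'$.

For $\zeta$ in the $k$th packet of layer $j+1$, put
\[
\lambda(t)=X(z_{j,k},t)-X(\zeta,t),\qquad\wt\lambda(t)=\wt X(z_{j,k},t)-\wt X(\zeta,t).
\]
By \eqref{eq:chi}, $\ell_j\le\lambda(s_{j+1}')\le4\ell_j$. The heights of the two particles are $O(\ell_j)$, so Lemma \ref{lem:motion}(2) gives
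\begin{equation}\label{eq:pos}
\tfrac34\ell_j\le\xi_k(t)-X(\zeta,t)\le5\ell_j\qquad\text{for }t\in I .
\end{equation}
Now let $j<n-1$. By \eqref{eq:IH}, $|\lambda-\wt\lambda|(s_{j+1})=o(\ell_{j+1})$. Applying Lemma \ref{lem:motion}(3) to both flows and subtracting, we get
\[
(\lambda-\wt\lambda)(s_{j+1}')=D_{j+1}(Y(\zeta,s_{j+1}))-D_{j+1}(\wt Y(\zeta,s_{j+1}))+o(\ell_{j+1}).
\]
Since $\sigma_{j+1}\delta_{j+1}=(j+1)\ell_j$, it follows from \eqref{eq:D} and \eqref{eq:IH} that
\[
j^{1/2}\ell_j\lesssim|\wt\lambda(s_{j+1}')|\lesssim j^{3/2}\ell_j .
\]
Lemma \ref{lem:motion}(2) for $\wt Z$ extends these bounds to $I$. With \eqref{eq:dj} we conclude that
\begin{equation}\label{eq:post}
j^{1/2}\ell_j\lesssim|\xi_k(t)-\wt X(\zeta,t)|\lesssim j^{3/2}\ell_j\qquad\text{for }t\in I .
\end{equation}
If $j=n-1$, then $\wt b^{\rm mid}=0$ on $I$ and \eqref{eq:post} is not needed.

\smallskip
\noindent\textbf{Step 3: The field of the packets.} Let $t\in I$. Each packet of layer $j+1$ has circulation $\Gamma=(j+1)^{-4}\ell_{j+1}^2$, and in both flows it lies at heights comparable to $\ell_{j+1}$. Note that
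\[
\Gamma\ell_{j+1}/\ell_j^2\approx v_j .
\]
Consider a point with $y\ge\ell_j/2$ whose horizontal distance from a packet is at least $m\ell_j$, where $m\ge0$. By \eqref{eq:KH}, the field of this packet there is $O(v_j/(1+m^2))$. In both flows the $k$th packet is within horizontal distance $o(j^2\ell_j)$ of $\xi_k$. Summing with the help of \eqref{eq:sep}, we find
\begin{equation}\label{eq:upper}
|b^{\rm mid}|+|\wt b^{\rm mid}|\lesssim v_j\qquad\text{for }y\ge\ell_j/2 .
\end{equation}

Now let $z=Z(\zeta,t)$ with $|\zeta-z_{j,k}|\le\ell_j/4$. By Lemma \ref{lem:motion}, $|x-\xi_k|\le\ell_j/2$ and $y\approx\ell_j$. By \eqref{eq:pos}, in the flow $Z$ the $k$th packet lies to the left of $z$, at horizontal distances between $\ell_j/4$ and $6\ell_j$. The formula for $\Im K$ in \eqref{eq:KH} shows that it contributes at least a positive absolute multiple of $v_j$ to $\Im b^{\rm mid}(z,t)$. By \eqref{eq:post}, the $k$th packet contributes $O(v_j/j)$ to $\wt b^{\rm mid}(z,t)$. All the other packets together contribute $O(v_j/j^4)$ to either field. Therefore
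\begin{equation}\label{eq:lower}
\Im(b^{\rm mid}-\wt b^{\rm mid})(Z(\zeta,t),t)\gtrsim v_j\qquad\text{for }\zeta\in\Lambda_j,\ t\in I .
\end{equation}

\smallskip
\noindent\textbf{Step 4: Conclusion.} Recall that $|I|\approx j^{-3}$. From \eqref{eq:diff}, \eqref{eq:start}, \eqref{eq:upper} and Gr\"onwall's inequality we get $d_j\lesssim j^{-3}v_j=\delta_j$ on $I$. This is the first claim. It makes the error term in \eqref{eq:diff} of size $O(L_jj^{-3}v_j+v_j/j)=o(v_j)$. So \eqref{eq:lower} gives $\partial_t(Y-\wt Y)\gtrsim v_j$ on $\Lambda_j\times I$. Integrating over $I$ and using \eqref{eq:start} proves the second claim.
\end{proof}

\section{Proof of main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Existence is part of Theorem \ref{thm:known}. Let $Z,\wt Z$ be the flows in $\D$ of two solutions with the same datum. Take $0<\ep\le e^{-1}$ and $L=\ln(1/\ep)$, and let
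\[
E(t)=\ep+\int_\D|Z(\zeta,t)-\wt Z(\zeta,t)|\,d\mu(\zeta).
\]
As $\wt Z$ preserves $\mu$, Lemma \ref{lem:b}(3) and \eqref{eq:phi} give $\int|b-\wt b|(\wt Z,t)\,d\mu\lesssim LE(t)$. Integrating Lemma \ref{lem:step} over $\D$, we obtain
\[
E(t)\lesssim E(t_0)+L\int_{t_0}^tE(s)\,ds\qquad\text{for }t_0\le t\le t_0+c/L .
\]
Hence $E(t)\le C_1E(t_0)$ on each such interval, where $c$ and $C_1>1$ depend only on $\Omega$ and $\|\w_0\|_\infty$. Iterating from $E(0)=\ep$ gives
\[
E(t)\le C_1^{1+tL/c}\,\ep=C_1\,\ep^{\,1-t(\ln C_1)/c}.
\]
Letting $\ep\to0$ shows that $Z=\wt Z$ for $t\le c/(2\ln C_1)$. Since $\|\w(\cdot,t)\|_\infty$ is conserved, we may repeat the argument on consecutive intervals of this length.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Under \eqref{eq:AN}, it is shown in \cite[Lemma 4.1]{AN} that the integral $\int_0^\theta\partial_r|\Psi'(re^{is})|^2\,ds$ is bounded uniformly for $\frac12\le r<1$ and $0\le\theta\le2\pi$. This implies Assumption \ref{ass}.

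Let $\Omega$ be a $C^{1,1/2}$ domain. By the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Po}, $\Psi'$ extends to a function in $C^{1/2}(\overline\D)$ with no zeros. This gives part (1) of the assumption. With $g$ and $R$ as in \S\ref{sec:change}, Cauchy's estimate gives $|g'|+|\nabla R|\lesssim y^{-1/2}$. Therefore, for $I=[\theta_1,\theta_2]$,
\[
\partial_y\int_IR_y\,dx=4\int_I|g'|^2\,dx-R_x(\theta_2,y)+R_x(\theta_1,y)=O\big(|I|/y+y^{-1/2}\big).
\]
Integrating from $y$ to $1$ yields $|\int_IR_y\,dx|\lesssim1+|I|\ln(1/y)$ for $y\le\ln2$ and $|I|\le2\pi$. With $r=e^{-y}$ this is part (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Fix a large $J$ and take the domain of \S\ref{sec:constr}. Part (1) is Lemma \ref{lem:domain}(1).

Let $Z^n$ and $\w_0^n$ be given by Lemma \ref{lem:fixed}, and denote the times $s_j$ of $Z^n$ by $s_j^n$. For each $j$ the functions $\w_j[Z^n]$ are equicontinuous, are supported in $\Lambda_j$, and have size $O(1/j)$. The layers are disjoint, so along a subsequence $\w_0^n$ converges uniformly to some $\w_0$ with $0\le\w_0\le1$. Viewed on $\Omega$, the function $\w_0$ is a uniform limit of continuous compactly supported functions, so it belongs to $C(\overline\Omega)$. Passing to a further subsequence, we may assume that $s_j^n\to s_j^\infty\lesssim j^{-2}$ for each $j\ge J$.

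For any sequence $a_n\in[0,1]$, the weights \eqref{eq:weight} of $Z^{n,a_n}$ converge uniformly to $\w_0$, because $\w_n[Z^n]=O(1/n)$. By Lemma \ref{lem:compact}, a subsequence of $Z^{n,a_n}$ converges locally uniformly to the flow of a Yudovich weak solution with initial vorticity $\w_0$.

First pass to a subsequence along which $Z^{n,0}\to Z$ and $Z^{n,1}\to\wt Z$. Proposition \ref{prop:cascade} gives
\[
Y(z_{j,1},s_j^\infty)-\wt Y(z_{j,1},s_j^\infty)\ge c\,\delta_j>0\qquad\text{for every }j\ge J .
\]
A solution on $[0,T]$ determines its flow on $[0,T]$, and $s_j^\infty\to0$. So these two solutions differ on $[0,T]$ for every $T>0$.

Now let $\tau\in[0,c\delta_J]$. The function
\[
a\mapsto Y^{n,0}(z_{J,1},s_J^n)-Y^{n,a}(z_{J,1},s_J^n)
\]
is continuous on $[0,1]$. It vanishes at $a=0$ and is at least $c\delta_J$ at $a=1$, so it takes the value $\tau$ at some $a_n$. A subsequential limit of $Z^{n,a_n}$ is the flow of a solution with initial vorticity $\w_0$, in which the particle $z_{J,1}$ has height $Y(z_{J,1},s_J^\infty)-\tau$ at time $s_J^\infty$. Different values of $\tau$ thus give different solutions.
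\end{proof}

\section{Appendix}\label{sec:app}

We record two elementary estimates that were used above.

\begin{lemma}\label{lem:kernel}
For $d>0$ let $k_d(z)=\min\{|z|^{-1},d|z|^{-2}\}$. Uniformly in $\zeta\in\mathbb C$,
\[
\int_U\frac{d\mu(z)}{|z-\zeta|}\lesssim1,\qquad\int_Uk_d(z-\zeta)\,d\mu(z)\lesssim\phi(d).
\]
For $z,\zeta,\zeta'\in\overline U$ with $|\zeta-\zeta'|\le d$, we have $|K(z,\zeta)|\lesssim|z-\zeta|^{-1}$ and
\[
|K(z,\zeta)-K(z,\zeta')|+|K(\zeta,z)-K(\zeta',z)|\lesssim k_d(z-\zeta)+k_d(z-\zeta').
\]
\end{lemma}

\begin{proof}
For the integrals, use the bound on $\rho$ where $|z-\zeta|\le1$ and the finiteness of $\mu$ elsewhere. The bound on $K$ follows from $|z-\zeta^*|\ge|z-\zeta|$. Now subtract the fractions in \eqref{eq:b}, using also $|1-\bar z\zeta|\ge|z-\zeta|$ when $U=\D$. This bounds each of the two differences by $C|\zeta-\zeta'|/(|z-\zeta||z-\zeta'|)$. With $a=\min\{|z-\zeta|,|z-\zeta'|\}$, each difference is therefore both $O(1/a)$ and $O(d/a^2)$.
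\end{proof}

\begin{lemma}\label{lem:gron}
Let $W$ be absolutely continuous on an interval of length $\tau$, and suppose that $|W'|\le A(|W|+\eta)$ with constants $A,\eta\ge0$. Then for all $t,t'$ in the interval,
\[
|W(t')-W(t)|\le(e^{A\tau}-1)\big(|W(t)|+\eta\big).
\]
\end{lemma}

\begin{proof}
Gr\"onwall's inequality gives $|W(s)|+\eta\le e^{A|s-t|}(|W(t)|+\eta)$. Insert this in the bound for $|W'|$ and integrate between $t$ and $t'$.
\end{proof}

\end{document}
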